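# Which objects does a negative-index lens cloak? A sharp criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two cloaking schemes use a negative-index shell whose loss tends to zero: the bare superlens of Milton and Nicorovici, and the complementary-media cloak of Lai, Chen, Zhang and Chan. For objects of fixed size, both have been justified only under smallness or thinness conditions. We find the sharp threshold for each scheme, at every frequency, for planar objects of any smooth shape and for bodies of revolution in space. Both thresholds are given by the sign of the normal derivative of one planar harmonic function. On one side of the threshold the object disappears. On the other it scatters exactly as if the device were absent. In particular, we disprove the Milton–Nicorovici conjecture that every finite object inside the cloaking region is cloaked.

## 1. Introduction

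### 1.1. Previous results

*The bare lens.* Milton and Nicorovici [MN] proved that a quasistatic cylindrical superlens with radii $r_1<r_2$ cloaks polarizable dipoles within the radius $\sqrt{r_2r_3}$, where $r_3=r_2^2/r_1$. For a slab, the cloaking region extends half a slab thickness from the surface. They suggested that "any object of finite extent lying entirely within the cloaking region of the slab lens" may be cloaked; see [MM, §4].

For the cylindrical lens, computations of Bruno and Lintner [BL] suggested otherwise. Bouchitté and Schweizer [BS] proved cloaking for an inclusion that shrinks with the loss. The strongest results for fixed objects are due to Nguyen: an arbitrary object is cloaked if it lies in a sufficiently small neighbourhood of a point of the lens surface [N4] or, for Maxwell's equations, of a curve on that surface [N5].

*The complementary cloak.* Lai et al. [L] proposed to cancel an arbitrary object by placing its negative mirror image in the shell. Nguyen [N2] justified a version of this scheme in the quasistatic regime. Nguyen and Nguyen [NN] did so at all frequencies, for objects in a layer $B_{\gamma r_2}\setminus B_{r_2}$ with $\gamma$ close to $1$. Examples in [N4, N5] show that some restriction is needed.

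To my knowledge, no sharp condition on a finite object was known for either scheme, even for a disc at zero frequency.

### 1.2. Setting

Let $d\in\{2,3\}$, $k\ge0$ and $L=\Delta+k^2$. A solution is *outgoing* if it satisfies Sommerfeld's condition when $k>0$, or tends to $0$ at infinity when $k=0$.

**The lens.** Let $\Omega_1\Subset\Omega_2\Subset\Omega_3$ be smooth bounded domains with connected boundaries. The *shell* is $\Omega_2\setminus\overline\Omega_1$, and $\mathcal A=\Omega_3\setminus\overline\Omega_2$. Let $F:\mathbb R^d\to\mathbb R^d$ be continuous, equal to the identity outside $\Omega_2$, and restrict to diffeomorphisms $\overline\Omega_2\setminus\Omega_1\to\overline{\mathcal A}$ and $\overline\Omega_1\to\overline\Omega_3$.

The *round lens* of [MN, NN] has $\Omega_j=B_{r_j}$, with $F(x)=r_2^2x/|x|^2$ in the shell and $F(x)=(r_3/r_1)x$ in $\Omega_1$.

When $k=0$ we also allow the *slab*. Here $\Omega_j=\{x_1<j-2\}$, with $F(x)=(-x_1,x')$ in the shell and $F(x)=(x_1+2,x')$ in $\Omega_1$. For the slab, solutions have finite Dirichlet integral and are taken modulo constants.

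**The object.** Let $D\Subset\mathcal A$ be a smooth bounded domain with connected complement. Let $a$ be a real, symmetric, bounded, uniformly elliptic matrix and $\sigma$ a real bounded function, with $(a,\sigma)=(I,1)$ outside $D$. If $d=3$, assume that $a$ is Lipschitz in $D$. Put $L_a=\operatorname{div}(a\nabla\,\cdot)+k^2\sigma$.

A criterion in terms of $D$ requires that $\partial D$ be a true interface, since otherwise $D$ could be enlarged at will. We use the following condition.

**(I)** For some $c>0$, either $a\ge(1+c)I$ in $D$ near $\partial D$, or $a\le(1-c)I$ in $D$ near $\partial D$.

**The two devices.** Write
$$F^*(a,\sigma)=|\det DF|\,\big(DF^{-1}(a\circ F)DF^{-T},\ \sigma\circ F\big).$$
Set $(A,\Sigma)=(a,\sigma)$ outside $\Omega_2$ and $(A,\Sigma)=F^*(I,1)$ in $\Omega_1$. In the shell, take $F^*(I,1)$ for the *bare lens* and $F^*(a,\sigma)$ for the *complementary cloak*. Let $s_\delta=-1-i\delta$ in the shell and $s_\delta=1$ elsewhere.

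Let $f\in L^2$ have compact support outside $\overline\Omega_3$, with $\int f=0$ if $k=0$. For $0<\delta<1$, let $u_\delta$ be the outgoing solution of
$$\operatorname{div}(s_\delta A\nabla u_\delta)+k^2s_0\Sigma u_\delta=f.\tag{1.1}$$
Let $u^i$ and $u^a$ be the outgoing solutions of $Lu^i=f$ and $L_au^a=f$.

The object is **cloaked** if $u_\delta\to u^i$, and **visible** if $u_\delta\to u^a$. In both cases we mean convergence in $H^1(B_R\setminus\overline\Omega_3)$ as $\delta\to0$, for every $R$ and every $f$. Under (I) the two alternatives exclude each other (Section 2).

### 1.3. Results

In three dimensions the main theorem assumes rotational symmetry. The source $f$ remains arbitrary.

**(R)** If $d=3$, then $\Omega_2,\Omega_3,D$ and $L_a$ are invariant under rotations about the $x_1$-axis.

When $d=3$, all potential theory takes place in the meridian plane $\{x_3=0\}$, with the *two-dimensional* Laplacian. We use the same letters for sets and their sections by this plane.

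Let $h$ be the bounded planar harmonic function in $\mathcal A\setminus\overline D$ with
$$h=1\ \text{ on }\partial\Omega_2,\qquad h=-1\ \text{ on }\partial\Omega_3,\qquad h=0\ \text{ on }\partial D .$$
Define
$$\kappa=\partial_\nu h\quad\text{on }\partial D,$$
where $\nu$ points out of $D$. This function depends neither on the frequency nor on the material of the object.

**Theorem 1.** *Assume (I) and (R).*

1. *If $\min\kappa>0$, the bare lens cloaks the object.*
2. *If $\min\kappa<0$, the bare lens leaves it visible.*
3. *If $\max\kappa>0$, the complementary cloak cloaks it.*
4. *If $\max\kappa<0$, the complementary cloak leaves it visible.*

| Sign of $\kappa$ | Bare lens | Complementary cloak |
|---|---|---|
| everywhere positive | cloaked | cloaked |
| takes both signs | visible | cloaked |
| everywhere negative | visible | visible |

We do not decide the borderline cases, namely $\min\kappa=0$ for the bare lens and $\max\kappa=0$ for the complementary cloak. Each occurs at most once in a family of compactly nested objects (Section 7).

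Let $h_0$ be the bounded planar harmonic function in $\mathcal A$ equal to $1$ on $\partial\Omega_2$ and $-1$ on $\partial\Omega_3$. For the round lens and the slab, $\{h_0>0\}$ is the Milton–Nicorovici cloaking region: $r_2<|x|<\sqrt{r_2r_3}$ and $0<x_1<1/2$, respectively.

**Corollary.** *Assume (I) and (R).*

(a) *For the round lens or the slab, fix $c\in\mathbb R$. Let $D$ be a disc or ball of radius $\varepsilon$ whose centre is at signed distance $c\,\varepsilon\log(1/\varepsilon)$ from $\{h_0=0\}$, counted positive towards the lens. For small $\varepsilon$, the three rows of the table apply when $c>2$, $|c|<2$ and $c<-2$, respectively.*

(b) *Every neighbourhood of the outer surface of a bare round lens contains visible objects.*

(c) *For any lens, the complementary cloak works whenever $\overline D$ meets $\{h_0\ge0\}$.*

Taking $0<c<2$ in (a) gives arbitrarily small homogeneous discs and balls that lie compactly inside the cloaking region and are not cloaked by the bare lens. Thus the Milton–Nicorovici conjecture is false, for the slab and for the round lens.

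The next theorem removes the thinness restriction in the geometry of [NN], without any symmetry. It concerns objects with an interface, whereas [NN] assumes that $a$ is Lipschitz across $|x|=\gamma r_2$.

**Theorem 2.** *Consider a bounded lens and a smooth domain $D$ with $\Omega_2\Subset D\Subset\Omega_3$. Let the object occupy $D\setminus\overline\Omega_2$, with $a$ Lipschitz there if $d=3$, and let (I) hold at $\partial D$. Then the complementary cloak cloaks it. For the round lens this includes $D=B_{\gamma r_2}$ for every $1<\gamma<r_3/r_2$.*

For small planar objects, (I) is unnecessary throughout the cloaking region.

**Theorem 3.** *Let $d=2$ and $h_0(x_0)>0$. There is $\varepsilon>0$, independent of $k$, $a$ and $\sigma$, such that both devices cloak every object in $B(x_0,\varepsilon)$.*

**Method.** We unfold the lens by Nguyen's reflections [N1], and combine the reflected fields as in his removal of localized singularities [N2, N3]. The resulting fields have sizes between $\delta^{1/2}$ and $\delta^{-1/2}$. We replace three-spheres inequalities by the fact that their growth exponents are subharmonic. A Green identity and a coercivity argument, of the kind used in the factorization method [KG], control the field on the object. The three sizes $\delta^{1/2}$, $1$ and $\delta^{-1/2}$ then account for the three boundary values of $h$. A positivity criterion of a similar type governs weighted polynomial approximation [PV].

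## 2. The object alone

We use the following propagation of smallness. Let $L_ag=0$ in a bounded domain $G$, let $B\Subset G$ be a ball, and let $K\subset G$ be compact. Then
$$\|g\|_{L^2(K)}\le C\|g\|_{L^2(B)}^{\alpha}\|g\|_{L^2(G)}^{1-\alpha},\tag{2.1}$$
with $C$ and $\alpha\in(0,1)$ independent of $g$. See [ARRV, Theorem 5.1] for $d=2$ or Lipschitz $a$, and [CW, Theorem 1.1] for piecewise Lipschitz $a$ with a smooth interface. In particular, $L_a$ has the unique continuation property.

Write $L^{-1}$ for convolution with the standard fundamental solution, outgoing if $k>0$, and $L_a^{-1}$ for the outgoing solution operator of $L_a$. Both map $H^{-1}$ sources with a fixed compact support boundedly into $H^1_{\rm loc}$, provided the sources have mean zero when $k=0$. Set
$$b_G(g,\phi)=\int_G\big(\nabla g\cdot\nabla\phi-k^2g\phi\big),$$
$$q(g,\phi)=\langle Qg,\phi\rangle=\int_D\big((a-I)\nabla g\cdot\nabla\phi-k^2(\sigma-1)g\phi\big).$$
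Thus $L_a=L-Q$.

Let $X=\{w\in H^1(D):Lw=0\}$. An incident field $w\in X$ produces the scattered field
$$Sw=L_a^{-1}Qw=L^{-1}Q(w+Sw),$$
and $L_a(w+Sw)=0$ in $D$. In particular $u^a=u^i+Su^i$. Define
$$N=\{w\in X:Sw=0\text{ outside }\overline D\},\qquad [w]=\operatorname{dist}_X(w,N),$$
$$t(w,w')=q(w+Sw,\overline{w'}).$$
By the definition of $N$,
$$\|Sw\|_{H^1(B_R\setminus\overline D)}\le C_R[w].\tag{2.2}$$

**Lemma 1.** (a) *$t(w,w')$ depends only on the classes of $w$ and $w'$ modulo $N$.*

(b) *Assume (I). If $w_n\rightharpoonup0$ in $X$ and $t(w_n,w_n)\to0$, then $w_n\to0$ in $X$.*

*Proof.* (a) Let $w_0\in N$, so that $Sw_0\in H^1_0(D)$. For $w\in X$, the equation $LSw_0=Q(w_0+Sw_0)$ gives
$$t(w_0,w)=-b_D(Sw_0,\overline w)=0 .$$
Put $y=w+Sw$. The coefficients are real and $L_aSw_0=Qw_0$, so
$$t(w,w_0)=q(y,\overline{w_0})=-(b_D+q)(y,\overline{Sw_0}).$$
This vanishes because $L_ay=0$ in $D$.

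(b) Put $v_n=Sw_n$ and $y_n=w_n+v_n$. Both tend to zero weakly in $H^1$ and strongly in $L^2$, on bounded sets and on $D$ respectively. Caccioppoli's inequality gives $\nabla y_n\to0$ in $L^2_{\rm loc}(D)$.

Take $0\le\chi\in C_c^\infty$ equal to $1$ near $\overline D$, and test $Lv_n=Qy_n$ with $\chi\overline v_n$. This gives
$$J_n:=\int\chi|\nabla v_n|^2=-\int_D(a-I)\nabla y_n\cdot\nabla\overline v_n+o(1).$$
By Cauchy–Schwarz, $0\le J_n\le\int_D|(a-I)\nabla y_n|^2+o(1)$. Moreover,
$$t(w_n,w_n)=\int_D(a-I)\nabla y_n\cdot\nabla\overline y_n+J_n+o(1).$$
Since the left side tends to zero,
$$\int_D(a-I)\nabla y_n\cdot\nabla\overline y_n\le o(1),\qquad \int_Da(I-a)\nabla y_n\cdot\nabla\overline y_n\le o(1).$$
By (I), one of the matrices $a-I$ and $a(I-a)$ is uniformly positive near $\partial D$. Hence $y_n\to0$ in $H^1(D)$, and $w_n=y_n-L^{-1}Qy_n\to0$. ∎

Under (I), the lemma shows that $N$ contains no infinite orthonormal sequence, so $\dim N<\infty$. If $u^a=u^i$ outside $\Omega_3$, then $u^i|_D\in N$ by analyticity. As $f$ varies, the fields $u^i|_D$ fill an infinite-dimensional space. Hence a visible object is not cloaked.

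## 3. Unfolding the lens

Fix $f$. Constants may depend on $f$, but not on $\delta$. Neither (I) nor (R) is used in this section.

**Lemma 2.** *Equation (1.1) has a unique solution $u=u_\delta$. There are a number $E\ge1$ and functions $p,z,\rho$, all depending on $\delta$, with $Lp=0$ in $\Omega_3$ and $Lz=0$ outside $\overline\Omega_2$, such that the following holds. Define $w\in X$ by*
$$w=u^i+z\quad\text{(bare lens)},\qquad w=p\quad\text{(complementary cloak)}.$$
*Then*
$$u=u^i+Sw+\rho\quad\text{outside }\Omega_3,\tag{3.1}$$
$$p+Sw=-\rho\quad\text{in }\Omega_2,\tag{3.2}$$
$$z+S(u^i+z-w)=\rho\quad\text{outside }\Omega_3.\tag{3.3}$$
*For every $R$,*
$$\|p\|_{H^1(\Omega_3\cap B_R)}+\|z\|_{H^1(B_R\setminus\overline\Omega_2)}\le C_RE,\qquad\|\rho\|_{H^1(B_R)}\le C_R\,\delta E.\tag{3.4}$$
*Finally,*
$$\delta E^2\le C\big(1+\|Sw\|_{L^2(\operatorname{supp}f)}\big)\le C'(1+[w]),\tag{3.5}$$
$$|t(w,w)|\le C(1+[w]).\tag{3.6}$$

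*Proof.* Steps 1–3 treat a bounded lens, and Step 4 treats the slab.

*Step 1: energy.* Put $E_0^2=\int_{\rm shell}A\nabla u\cdot\nabla\overline u$ and $E=1+E_0$. For large $R$, the integral $\int_{\partial B_R}\overline u\,\partial_ru$ has nonpositive real part and nonnegative imaginary part, since $u$ is outgoing. Multiplying (1.1) by $\overline u$ and taking imaginary and real parts gives
$$\delta E_0^2\le\Big|\int f\overline u\Big|,\qquad\|\nabla u\|_{L^2(B_R)}^2\le C\big(E^2+\|u\|_{L^2(B_R)}^2\big).\tag{3.7}$$

For any $\delta\in[0,1]$, an outgoing solution with $f=0$ that equals a constant $c$ in the shell must vanish. Indeed, the equation gives $kc=0$, so $u-c$ is a solution vanishing in the shell. Unique continuation on each side of the shell gives $u\equiv c$, and the outgoing condition gives $c=0$.

Together with (3.7), this proves uniqueness for $\delta>0$. Existence follows from the Fredholm alternative, since $1$ and $-1-i\delta$ lie in a common open half-plane whose boundary passes through $0$.

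We also have
$$\|u\|_{H^1(B_R)}\le C_RE.\tag{3.8}$$
Otherwise, a sequence of functions $u/\|u\|_{H^1(B_R)}$ would converge weakly to an outgoing solution with $f=0$ that is constant in the shell. The limit would be nonzero by the second inequality in (3.7), a contradiction.

*Step 2: unfolding.* Define $u_1$ on $\mathcal A$ and $u_2$ on $\Omega_3$ by $u=u_1\circ F$ in the shell and $u=u_2\circ F$ in $\Omega_1$. Then $u_1=u$ on $\partial\Omega_2$, $u_1=u_2$ on $\partial\Omega_3$, and $Lu_2=0$.

Let $\theta=0$ for the bare lens and $\theta=1$ for the complementary cloak. Consider a test function equal to $\phi_0$ outside $\Omega_2$ and to $\phi\circ F$ in $\Omega_2$. After changing variables, (1.1) reads
$$b_{\mathbb R^d\setminus\Omega_2}(u,\phi_0)+q(u,\phi_0)-b_{\mathcal A}(u_1,\phi)-\theta q(u_1,\phi)+b_{\Omega_3}(u_2,\phi)=\ell(\phi)-\int f\phi_0,\tag{3.9}$$
where
$$\ell(\phi)=i\delta\int_{\mathcal A}\big(I+\theta(a-I)\big)\nabla u_1\cdot\nabla\phi,\qquad|\ell(\phi)|\le C\delta E\|\nabla\phi\|_{L^2(\mathcal A)}.$$

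Let $U$ equal $u$ outside $\Omega_3$, $u-u_1+u_2$ in $\mathcal A$, and $u_2$ in $\Omega_2$. The traces match, so $U\in H^1_{\rm loc}$. Taking $\phi_0=\phi$ in (3.9) gives
$$LU=f+Q(u-\theta u_1)-\ell.\tag{3.10}$$
Define $p=u^i-u_2$ in $\Omega_3$ and $z=u-u^i-L^{-1}Qu$ outside $\overline\Omega_2$. Then $Lp=0$ and $Lz=0$. By the definition of $S$ we have $L^{-1}Qu=S(u^i+z)$, so
$$u=u^i+z+S(u^i+z)\quad\text{outside }\overline\Omega_2.\tag{3.11}$$

We claim that
$$U=u^i+Sw+\rho\quad\text{in }\mathbb R^d,\tag{3.12}$$
where $\rho=-L^{-1}\ell$ if $\theta=0$ and $\rho=-L_a^{-1}\ell$ if $\theta=1$. For $\theta=0$ this is immediate from (3.10). For $\theta=1$ we have $u-u_1=(U-u^i)+p$ in $\mathcal A$. Thus (3.10) becomes $L_a(U-u^i)=Qp-\ell$, which proves the claim.

Restricting (3.12) gives (3.1) and (3.2), and comparison with (3.11) gives (3.3). Estimate (3.4) follows from (3.8) and the bound on $\ell$. By (3.7) and (3.1),
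$$\delta E^2\le C\big(1+\|Sw\|_{L^2(\operatorname{supp}f)}+\delta E\big).$$
Absorbing the last term and using (2.2) gives (3.5).

*Step 3: a Green identity.* Put $e=p+Sw$ in $\Omega_3$ and $y=w+Sw$ in $D$. Then $Le=Qy$. Extend $\xi=u_1-u_2$ from $\mathcal A$ to an element of $H^1_0(\Omega_3)$ of norm $O(E)$.

By (3.2), $\phi=\overline{e+\rho}$ vanishes in $\Omega_2$, so it may be used in (3.9) with $\phi_0=0$. This gives
$$b_{\Omega_3}(\xi,\phi)+\theta q(u_1,\phi)=-\ell(\phi).$$
The right side and the terms containing $\rho$ are $O(\delta E^2)$. Taking conjugates and using $b_{\Omega_3}(e,\overline\xi)=-q(y,\overline\xi)$, we obtain
$$q(y,\overline\xi)-\theta q(e,\overline u_1)=O(\delta E^2).$$
If $\theta=0$, then $\xi=u-U=w-u^i-\rho$ on the object. If $\theta=1$, then $e=y$ and $\xi-u_1=-u_2=w-u^i$ there. In both cases,
$$t(w,w-u^i)=O(\delta E^2).$$
Lemma 1(a) gives $|t(w,u^i)|\le C[w]$. Now (3.6) follows from (3.5).

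*Step 4: the slab.* Here $k=0$ and all the forms involve only gradients. Work in the space of functions with gradient in $L^2(\mathbb R^d)$, modulo constants. The Lax–Milgram theorem provides $u$ and $\rho$. The energy identity gives $\delta E_0^2\le|\int f\overline u|$ and $\|\nabla u\|_{L^2(\mathbb R^d)}\le CE$, and we have $\|\nabla\rho\|_{L^2(\mathbb R^d)}\le C\delta E$.

Normalize $\rho$ to have mean zero on $B_1$, and choose the constant in $u$ so that (3.12) holds exactly. This is possible because $S$ annihilates constants. Steps 2 and 3 now apply with global $L^2$ norms of gradients. In Step 3, extend $\xi$ evenly across $x_1=0$ and by zero to $x_1<-1$. The local bounds (3.4) follow from the gradient bounds, (3.2), (3.3) and Poincaré's inequality. ∎

## 4. Growth exponents are subharmonic

Fix a sequence $\tau_n\to\infty$. For a sequence of functions $g=(g_n)$ on an open set, define the *growth exponent*
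$$\psi_g(x)=\lim_{s\downarrow0}\ \limsup_{n\to\infty}\frac1{\tau_n}\log\|g_n\|_{L^2(B(x,s))}.$$
It is upper semicontinuous, and $\psi_{g+g'}\le\max(\psi_g,\psi_{g'})$. If $\psi_g<c$ on a compact set, then $\|g_n\|_{L^2}\le e^{c\tau_n}$ on a neighbourhood of that set for large $n$. For solutions of $Lg_n=0$, interior estimates allow the $L^2$ norm to be replaced by the $C^1$ norm.

Inequality (2.1) has the following consequence.

**(P)** *Suppose all $g_n$ solve $Lg_n=0$, or all solve $L_ag_n=0$, in a connected open set. If $\psi_g\le0$ there and $\psi_g<0$ at one point, then $\psi_g<0$ throughout.*

When $d=3$, use cylindrical coordinates $(x_1,r,\varphi)$. A function has *order* $j$ if it has the form $g(x_1,r)e^{ij\varphi}$. We allow subharmonic functions to be identically $-\infty$.

**Lemma 3.** *Let $Lg_n=0$ in an open set $G$, and suppose $\psi_g<+\infty$. If $d=2$, then $\psi_g$ is subharmonic. If $d=3$, $G$ is rotation invariant and all $g_n$ have the same order, then $\psi_g$ is rotation invariant and is subharmonic in the meridian plane.*

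*Proof.* **The plane.** We treat the more general equation $\Delta g+Vg=0$, where $V$ is a fixed smooth real function. Since $\psi_g=\max(\psi_{\operatorname{Re}g},\psi_{\operatorname{Im}g})$, we may assume the solutions are real.

For one solution $g$, put $W=g^2+|\nabla g|^2$ and write $\nabla^2g=T-\frac12VgI$. The matrix $T$ is symmetric, traceless and $2\times2$, so $T^2=\lambda^2I$ for some $\lambda\ge0$. Direct computation gives
$$\nabla W=2T\nabla g+(2-V)g\nabla g,\qquad\Delta W\ge4\lambda^2-CW,$$
where $C$ depends only on local $C^1$ bounds for $V$. Therefore
$$W\Delta W-|\nabla W|^2\ge4\lambda^2g^2-C\lambda|g|W-CW^2\ge-C'W^2 .$$
So $\log W+C'|x|^2$ is subharmonic where $W>0$. At zeros of $W$ the sub-mean inequality is trivial.

The functions $\psi_n=(2\tau_n)^{-1}(\log W_n+C'|x|^2)$ are thus subharmonic. They are locally uniformly bounded above, and
$$\psi_g(x)=\limsup_{n\to\infty,\ x'\to x}\psi_n(x').$$
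Choose a subsequence and points $x_n\to x$ attaining this limit. Apply the sub-mean inequality on circles of a fixed small radius about $x_n$. Fatou's lemma gives the sub-mean inequality for $\psi_g$ at $x$.

**Space, off the axis.** Write $g_n=r^{-1/2}\tilde g_n(x_1,r)e^{ij\varphi}$. Then
$$\big(\partial_1^2+\partial_r^2+k^2-(j^2-\tfrac14)r^{-2}\big)\tilde g_n=0,$$
and the planar case applies.

**Space, on the axis.** In the meridian plane, $\psi=\psi_g$ is even in $x_2$. Suppose the sub-mean inequality fails for a disc $B\Subset G$ centred on the axis. Then there is a harmonic polynomial $P$, even in $x_2$, with $P\ge\psi$ on $\partial B$ and $P<\psi$ at the centre.

Add a positive constant to $P$ so that $\max_{\overline B}(\psi-P)=0$. Now $\psi-P\le-c_0<0$ on $\partial B$. In each open half-disc, the maximum principle gives $\psi-P\le-c_0\omega$, where $\omega$ is the harmonic measure of the semicircle. So the maximum is attained on the open diameter. Near a maximum point, $\omega\ge c|x_2|$ by Hopf's lemma.

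Move that point to the origin, and multiply $g_n$ by $e^{-\tau_n\psi(0)}$. For some $\beta\in\mathbb R$ and $c,C>0$, we then have
$$\psi(0)=0,\qquad\psi(x)\le\beta x_1-cr+C|x|^2\quad\text{near }0\text{ in }\mathbb R^3.\tag{4.1}$$
We show that this is impossible.

If $\beta=0$, apply (2.1) for $L$ to the balls of radii $s/2$, $2s$ and $10s$ about $(0,s,0)$. By scaling, $\alpha$ can be chosen independent of small $s$. We obtain $\psi(0)\le-\alpha cs/2+C's^2$, which is negative for small $s$.

If $\beta\ne0$, put
$$\Phi=\beta x_1+(C+1)x_1^2-(C+2)r^2 .$$
By (4.1), $\psi-\Phi\le-|x|^2$ near $0$. The gradient $\nabla\Phi(0)$ is a nonzero multiple of $e_1$, and
$$\Phi''(e_1,e_1)+\Phi''(\zeta,\zeta)=-2<0\quad\text{for every unit vector }\zeta\perp e_1 .$$
This is Hörmander's sub-ellipticity condition for the weight $-\Phi$. The Carleman estimate [H, §8.3] therefore gives
$$\|e^{-\tau\Phi}\phi\|_{L^2}\le C\|e^{-\tau\Phi}L\phi\|_{L^2}$$
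for large $\tau$ and all smooth $\phi$ supported in a fixed small ball about $0$.

Take $\tau=\tau_n$ and $\phi=\chi g_n$, where $\chi$ is a cutoff equal to $1$ near $0$. Then $L\phi$ is supported where $\psi-\Phi$ is bounded above by a negative constant, so the right side is $O(e^{-c'\tau_n})$ with $c'>0$. Since $\Phi(0)=0$, this gives $\psi(0)\le-c'$, again contradicting (4.1). ∎

We also need an elementary fact. Suppose $\psi$ is subharmonic near a boundary point $x$ of a smooth planar open set, and $\psi\le c$ in that set. Then $\psi(x)\le c$. Indeed, area means over shrinking discs and upper semicontinuity give $\psi(x)\le\frac12c+\frac12\psi(x)$. We say that *upper bounds pass to the boundary*.

## 5. Comparison with $h$

Set
$$G^+=\Omega_3,\quad O^+=\Omega_2,\qquad G^-=\mathbb R^d\setminus\overline\Omega_2,\quad O^-=\mathbb R^d\setminus\overline\Omega_3 .$$

**Proposition 4.** *Assume (R) and fix a sign $\pm$. Let $Lg_n=0$ in $G^\pm$, and let $v_n=L^{-1}\mu_n$ with $\mu_n\in H^{-1}$ supported in $\overline D$. If $d=3$, assume that all $g_n$ and $v_n$ have the same order. Suppose*
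$$\psi_g\le1\ \text{ in }G^\pm,\qquad\psi_v\le0\ \text{ outside }\overline D,\qquad\psi_{g+v}\le-1\ \text{ in }O^\pm .$$

(a) *If $\pm\kappa>0$ on all of $\partial D$, then $g_n\to0$ in $H^1(D)$ and $v_n\to0$ in $H^1_{\rm loc}(\mathbb R^d\setminus\overline D)$.*

(b) *If $\pm\kappa(x_0)>0$ at some $x_0\in\partial D$, and $\psi_g\le0$ in $D$, then there is a ball $B\subset\mathcal A$ about $x_0$ with $\psi_g\le0$ in $B$ and $\psi_{g+v}<0$ in $B\setminus\overline D$.*

*Proof.* Put $H=\pm h$ and $m=\max(0,\max_{\overline D}\psi_g)$. In $G^\pm\setminus\overline D$ we have
$$\psi_{g+v}\le\max(\psi_g,0),\qquad\psi_g\le\max(\psi_{g+v},0).\tag{5.1}$$
By Lemma 3, $\psi_{g+v}$ is subharmonic there, and it is at most $1$. Its upper limits at the boundary of $\mathcal A\setminus\overline D$ are:

- at most $-1$ on $\partial O^\pm$, where $H=1$, since upper bounds pass to the boundary;
- at most $1$ on $\partial G^\pm$, where $H=-1$;
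- at most $m$ on $\partial D$, where $H=0$, by (5.1) and upper semicontinuity of $\psi_g$.

The maximum principle, which also holds in subdomains of a strip for functions bounded above, gives
$$\psi_{g+v}\le m-H\quad\text{in }\mathcal A\setminus\overline D.\tag{5.2}$$

(b) Here $m=0$, since upper bounds pass to the boundary. Also $H>0$ in $B\setminus\overline D$ for a small disc $B$ about $x_0$. The conclusions follow from (5.2) and (5.1). When $d=3$, the ball with the same centre and radius lies in the set swept out by rotating this disc.

(a) Now $H>0$ in $\mathcal V\setminus\overline D$ for a neighbourhood $\mathcal V\Subset\mathcal A$ of $\overline D$. If $m>0$, then (5.2) and (5.1) give $\psi_g<m$ in $\mathcal V\setminus\overline D$. But $\psi_g$ is subharmonic in all of $\mathcal V$ and attains the value $m$ on $\overline D$. This contradicts the maximum principle. Hence $m=0$, and $\psi_{g+v}<0$ in $\mathcal V\setminus\overline D$.

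Take $\chi\in C_c^\infty(\mathcal V)$ equal to $1$ near $\overline D$, and put $\eta_n=[L,\chi](g_n+v_n)$. Then $\eta_n\to0$ in $L^2$. Since $L(\chi(g_n+v_n))=\mu_n+\eta_n$,
$$\chi(g_n+v_n)=v_n+L^{-1}\eta_n.\tag{5.3}$$
Thus $g_n=L^{-1}\eta_n$ in $D$, and $v_n=-L^{-1}\eta_n$ outside $\operatorname{supp}\chi$. The support of $\chi$ can be taken arbitrarily close to $\overline D$, so (a) follows. ∎

## 6. Proofs of the theorems

Take any sequence $\delta_n\to0$ and put $\tau_n=\frac12\log(1/\delta_n)$. We usually omit the index $n$. For $d=2$ let $\Pi$ be the identity. For $d=3$ let $\Pi$ be the Fourier projection onto an arbitrary fixed order. It commutes with $L$ and $L^{-1}$, and by (R) with $L_a$ and $S$.

If $M=M_n\ge1$ and $\delta E^2\le CM$, then $E\le Ce^{\tau}M$ and $\delta E\le Ce^{-\tau}M$. So (3.4) gives
$$\psi_{\Pi p/M}\le1,\qquad\psi_{\Pi z/M}\le1,\qquad\psi_{\Pi\rho/M}\le-1.\tag{6.1}$$
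By (3.5), this applies to every $M\ge1+[w]$.

### Proof of Theorem 1

Let $w_*=0$ in cases 1 and 3, and $w_*=u^i|_D$ in cases 2 and 4. Let $Y=X$ in cases 2 and 3. In cases 1 and 4 let $Y=X/N$, identified with $N^\perp\subset X$. Put $M=1+\|w\|_Y$. We will prove that
$$(w-w_*)/M\rightharpoonup0\quad\text{in }Y.\tag{6.2}$$

First we show that (6.2) implies the theorem. Suppose $M\to\infty$ along a subsequence. The elements $w/M$ of $Y$ then tend weakly to zero, while their norms tend to $1$. By (3.6), $t(w/M,w/M)\to0$. This contradicts Lemma 1.

So $M$ is bounded, and $w\rightharpoonup w_*$ in $Y$. By (2.2) and interior regularity, $Sw\to Sw_*$ in $H^1(B_R\setminus\overline\Omega_3)$. Also $\|\rho\|_{H^1(B_R)}=O(\delta^{1/2})$. Hence (3.1) gives $u_\delta\to u^i+Sw_*$, as required.

It remains to prove (6.2). When $Y=X/N$, it suffices to show that $\Pi S(w-w_*)/M\to0$ locally outside $\overline D$ for every $\Pi$. Indeed, every weak limit point of $(w-w_*)/M$ then lies in $N\cap N^\perp=\{0\}$.

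**Case 1: bare lens, $\min\kappa>0$.** Apply Proposition 4(a), with the sign $+$, to
$$g=\Pi p/M,\qquad v=\Pi Sw/M.$$
Its hypotheses follow from (6.1), (2.2) and (3.2). It gives $\Pi Sw/M\to0$ outside $\overline D$, which proves (6.2).

**Case 2: bare lens, $\min\kappa<0$.** Here $z/M=(w-w_*)/M$ is bounded in $H^1(D)$, and (3.3) reads $z=\rho$ outside $\Omega_3$. Apply Proposition 4(b), with the sign $-$, to $g=\Pi z/M$ and $v=0$. We obtain $\psi_g\le0$ in $B\cup D$, with strict inequality somewhere. By (P), $\psi_g<0$ in $D$. This holds for every $\Pi$, so $z/M\rightharpoonup0$ in $X$.

**Case 3: complementary cloak, $\max\kappa>0$.** Here $w=p$. Apply Proposition 4(b), with the sign $+$, to
$$g=\Pi p/M,\qquad v=\Pi Sp/M .$$
The sequence $g$ is bounded in $H^1(D)$, and $v$ is bounded in $H^1_{\rm loc}(\mathbb R^d)$. The remaining hypotheses follow from (6.1) and (3.2). We obtain $\psi_{g+v}\le0$ in $B\cup D$ and $\psi_{g+v}<0$ in $B\setminus\overline D$.

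The sum solves $L_a(g+v)=0$ in $\Omega_3$, including across $\partial D$. By (P), $\psi_{g+v}<0$ in $D$. This holds for every $\Pi$, so $y=(p+Sp)/M\rightharpoonup0$ in $H^1(D)$. Therefore $p/M=y-L^{-1}Qy\rightharpoonup0$.

**Case 4: complementary cloak, $\max\kappa<0$.** Again $w=p$. Put $M'=M+\|\Pi z\|_{H^1(D)}$, and apply Proposition 4(a), with the sign $-$, to
$$g=\frac{\Pi z}{M'},\qquad v=\frac{S\Pi z+\Pi S(u^i-p)}{M'}.$$
Its hypotheses follow from (6.1), (2.2) and (3.3). The first conclusion is $\|\Pi z\|_{H^1(D)}=o(M')$. Hence $M'/M\to1$ and $S\Pi z/M\to0$. The second conclusion then gives $\Pi S(p-u^i)/M\to0$ outside $\overline D$, which proves (6.2). ∎

**Remark (nonsymmetric objects in space).** Cases 1 and 2 do not use the symmetry of $a$ and $\sigma$. In them one may also apply Proposition 4 to a body of revolution $D'\Subset\mathcal A$ in place of $D$, and identify the weak limits by analyticity. So the bare lens cloaks any object satisfying (I) that is contained in some $D'$ with $\min\kappa_{D'}>0$. It leaves visible any such object that contains some $D'$ with $\min\kappa_{D'}<0$.

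### Proof of Theorem 2

Set $(a,\sigma)=(I,1)$ in $\Omega_2$. The definitions of Section 2 and Lemma 1 apply unchanged to $D$, and $q$ involves only $D\setminus\overline\Omega_2\subset\mathcal A$. For $\theta=1$, the proofs of (3.1), (3.2), (3.5), (3.6) and the bounds on $p$ and $\rho$ do not involve $z$. They also apply unchanged.

Put $M=1+\|p\|_{H^1(D)}$. The sequence $y=(p+Sp)/M$ is bounded in $H^1(D)$ and solves $L_ay=0$. In $\Omega_2$ it equals $-\rho/M$, which tends to zero. By unique continuation, every weak limit point of $y$ vanishes in $D$. Hence $p/M=y-L^{-1}Qy\rightharpoonup0$. This is (6.2) with $Y=X$ and $w_*=0$, and the conclusion follows as above. ∎

### Proof of Theorem 3

Choose $s>0$ so that $\overline{B(x_0,2s)}\subset\mathcal A$ and $h_0>0$ on this disc. Put $K=\{s\le|x-x_0|\le2s\}$ and $D=B(x_0,\varepsilon)$. Let $\omega_\varepsilon$ be the harmonic measure of $\partial D$ in $\mathcal A\setminus\overline D$. It tends to zero uniformly on $K$ as $\varepsilon\to0$. Fix $\varepsilon<s$ with $2\omega_\varepsilon<h_0$ on $K$.

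Put $M=1+\|Sw\|_{L^2(\operatorname{supp}f)}$ and $e=(p+Sw)/M$. By (3.2), (3.4) and (3.5), we have $\psi_e\le1$ in $\Omega_3$ and $\psi_e\le-1$ in $\Omega_2$. Lemma 3 and the maximum principle give
$$\psi_e\le2\omega_\varepsilon-h_0\quad\text{in }\mathcal A\setminus\overline D .$$
So $\psi_e<0$ on $K$. Apply (5.3) with a cutoff whose gradient is supported in $K$. It shows that $Sw/M\to0$ in $H^1_{\rm loc}$ outside $\overline{B(x_0,2s)}$. Hence $M=1+o(M)$, so $M$ is bounded. Now (3.1) gives $u_\delta\to u^i$. ∎

## 7. Evaluating the criterion

All computations in this section are planar.

**Proof of the Corollary.** (a) Let $x_\varepsilon$ be the centre of $D$, and put $y=x-x_\varepsilon$ and $\beta=\nabla h_0(x_\varepsilon)$. The number $|\beta|$ has a positive limit as $\varepsilon\to0$.

Let $\mathcal G=-\log|y|+g(x)$ be the Green function of $\mathcal A$ with pole $x_\varepsilon$. The harmonic function $g$ and its derivatives are bounded near $x_\varepsilon$, uniformly in $\varepsilon$. Set
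$$\lambda=\frac{h_0(x_\varepsilon)}{\log(1/\varepsilon)+g(x_\varepsilon)}=\big(c|\beta|+o(1)\big)\varepsilon,\qquad\tilde h=h_0-\lambda\mathcal G-\varepsilon^2\frac{\beta\cdot y}{|y|^2}.$$
On $\partial\mathcal A$ we have $\tilde h-h=O(\varepsilon^2)$. On $\partial D$,
$$\tilde h-h=\big(h_0-h_0(x_\varepsilon)-\beta\cdot y\big)-\lambda\big(g-g(x_\varepsilon)\big),$$
which is $O(\varepsilon^2)$ together with its angular derivatives.

The maximum principle gives $\tilde h-h=O(\varepsilon^2)$ throughout $\mathcal A\setminus\overline D$. Boundary estimates, after rescaling by $\varepsilon$, give $\partial_\nu(\tilde h-h)=O(\varepsilon)$ on $\partial D$. Therefore
$$\kappa=\lambda/\varepsilon+2\beta\cdot\nu+O(\varepsilon)=c|\beta|+2\beta\cdot\nu+o(1).$$
Thus $\min\kappa=(c-2)|\beta|+o(1)$ and $\max\kappa=(c+2)|\beta|+o(1)$, and Theorem 1 applies.

(b) Fix any $s\in(r_2,r_3)$. Take a C-shaped domain $D\subset B_s\setminus\overline B_{r_2}$, symmetric about the axis, whose boundary contains the whole circle $|x|=s$ except a short arc $J$ centred on the axis.

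In the annulus $s<|x|<r_3$ we have $h\le h_J$, where $h_J$ is harmonic with boundary values $\mathbf 1_J$ on the inner circle and $-1$ on the outer one. Both functions vanish at the point opposite $J$, so $\kappa\le\partial_rh_J$ there. As $|J|\to0$, this derivative tends to $-1/(s\log(r_3/s))<0$. Hence $\min\kappa<0$ when $J$ is short.

(c) Suppose $\kappa\le0$ everywhere. Then $h$, extended by zero to $D$, is superharmonic in $\mathcal A$. It is not harmonic, since it vanishes on an open set. Hence $h>h_0$ in $\mathcal A$, and so $h_0<0$ on $\overline D$. Therefore $\max\kappa>0$ whenever $\overline D$ meets $\{h_0\ge0\}$. ∎

**The borderline cases.** Let $D'\Subset D$ be admissible domains, and suppose $\pm\kappa_D\ge0$ everywhere. Then $\pm h_D$, extended by zero, is subharmonic in $\mathcal A$. The maximum principle gives $\pm h_D\le\pm h_{D'}$ in $\mathcal A\setminus\overline{D'}$, so $\pm h_{D'}\ge0$ in $D\setminus\overline{D'}$. By Hopf's lemma, $\pm\kappa_{D'}>0$ everywhere. Thus each of the equalities $\min\kappa=0$ and $\max\kappa=0$ holds for at most one member of a compactly nested family.
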